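\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{Theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{Definition}{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\ve}{\varepsilon}
\newcommand{\be}{\mathbf e}
\newcommand{\one}{\mathbf 1}
\newcommand{\DD}{\mathbf D}
\newcommand{\M}{\mathsf M}
\newcommand{\mc}[1]{\mathcal{#1}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}

\begin{document}

\title[Onsager's law for self-diffusion]{Onsager's limiting law for the self-diffusion of ions in dilute electrolytes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
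We study a tagged ion in a three-dimensional gas of charged Brownian hard spheres. In 1945 Onsager predicted that its self-diffusion constant falls below the bare value by an explicit multiple of the square root of the concentration. We prove this law, uniformly in the volume, for arbitrary valences, radii and mobilities, with or without Rotne--Prager--Yamakawa hydrodynamic interactions. The proof matches a corrector and a divergence-free flow in two dual variational formulas. The equilibrium estimates come from a maximum principle and require neither charge symmetry nor a cluster expansion.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The primitive model of an electrolyte is a gas of charged hard spheres (ions) which diffuse in a three-dimensional solvent. The ion labelled $i$ has position $x_i$, valence $z_i$ and bare diffusion constant $D_i$. If the flow of the solvent is ignored, the positions solve
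\begin{equation}\label{eq:sde}
dx_i=-D_i\sum_{j\ne i}\nabla_{x_i}\frac{\ell\, z_iz_j}{|x_i-x_j|}\,dt+\sqrt{2D_i}\,dW_i ,
\end{equation}
with reflection when two spheres touch. Here $\ell$ is the Bjerrum length and the $W_i$ are independent Brownian motions. The ions belong to finitely many species $\alpha$, of densities $n_\alpha$. We follow a tagged ion, labelled $0$. Its mean square displacement in a given direction grows like $2\DD t$, and $\DD$ is called its self-diffusion constant.

At low density each ion is surrounded by a screening cloud of radius $\kappa^{-1}$, where $\kappa^2=4\pi\ell\sum_\alpha n_\alpha z_\alpha^2$ \cite{DH}. The cloud lags behind the ion and slows it down. Onsager \cite{On45} (see also \cite{GH}) computed this effect and found
\begin{equation}\label{eq:law}
\frac{\DD}{D_0}=1-\frac{z_0^2\,\kappa\ell}{3}\big(1-\sqrt d\big)+o(\kappa\ell),
\qquad
d=\frac{1}{\sum_\alpha n_\alpha z_\alpha^2}\sum_\alpha n_\alpha z_\alpha^2\,\frac{D_\alpha}{D_0+D_\alpha}.
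\end{equation}
The correction is of the order of the square root of the concentration. For monovalent ions of equal mobilities it is $(2-\sqrt2)\kappa\ell/6$.

Formula \eqref{eq:law} is one of the classical limiting laws of electrochemistry. Its derivations and extensions close the hierarchy of correlation functions at the level of pairs \cite{OF,On45}, use mode coupling, or linearize the Dean equation \cite{Dean,DD}. We refer to \cite{BJRI} for a recent comparison of these approaches. None of them controls the terms which are neglected.

On the mathematical side, the equilibrium theory is well developed \cite{BM}. Debye screening at low density was proved by cluster expansions \cite{BF,Imb}, and the Debye--H\"uckel asymptotics of charge symmetric systems were obtained in \cite{Ken}. For short range forces there is also a theory of the tagged particle, which gives an invariance principle and a variational formula \cite{KV,DFGW,Spohn}, and the positivity of $\DD$ in the presence of hard cores \cite{Osada}. For the symmetric exclusion process, $\DD$ is a smooth function of the density \cite{LOV}, in contrast with \eqref{eq:law}. To our knowledge the literature contains no proof of \eqref{eq:law}, nor of the order of magnitude of the correction.

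In this paper we prove \eqref{eq:law}. The temperature, valences, radii and bare diffusion constants are fixed and arbitrary. The estimates are uniform in the volume, so the thermodynamic limit may be taken before the dilute limit. We also prove that hydrodynamic interactions do not change the law: at this order there is no electrophoretic effect on self-diffusion.

The constant $\DD$ is an infimum over correctors, and $1/\DD$ is bounded by the energy of any unit flow. We construct a corrector and a flow whose energies agree to first order. Matching dual variational problems in this way is a familiar device in homogenization; see \cite{JKO}, and \cite{BBCCM} for slow-fast systems of interacting diffusions. Its advantage here is that no relaxation estimate for the dynamics is needed. Our flow is exactly divergence free. Its leading term moves the tagged ion in a frozen environment, as in \cite{DFGW}, and its next term carries inverse Boltzmann weights, as in the lower bounds of \cite{SY}.

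What remains is to estimate local observables at equilibrium. Without charge symmetry the sine-Gordon measure is not positive, and we do not use it. We bound exponential moments of the electric potential by a maximum principle for test charges. A related principle for the one-component gas is due to Thoma \cite{Thoma}. We then treat the potential as the solution of a Poisson--Boltzmann equation with a random source, and subtract the solution of the linear equation in the manner of \cite{DPD}.

\subsection{Plan}
Section \ref{sec:model} defines the model and the constant $\DD$. The result is stated in Section \ref{sec:main} and proved in Section \ref{sec:proof}. Section \ref{sec:open} lists some open questions. Two appendices contain the maximum principle and an estimate on clusters of ions.

\section{From the microscopic model to a variational problem}\label{sec:model}

\subsection{Microscopic model}

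The index $\alpha$ runs over a finite set of species, and sums over $\alpha$ do not include the tagged ion. Species $\alpha$ has valence $z_\alpha\in\R\setminus\{0\}$, radius $4\pi\ell r_\alpha>0$, bare diffusion constant $D_\alpha>0$ and activity $\lambda c_\alpha>0$, where
\begin{equation}\label{eq:neutral}
\sum_\alpha c_\alpha z_\alpha=0,\qquad \sum_\alpha c_\alpha z_\alpha^2=1 .
\end{equation}
The tagged ion has parameters $z_0\in\R$ and $r_0,D_0>0$, which may or may not be those of one of the species. We write $r_-$ and $r_+$ for the smallest and the largest of $r_0$ and the $r_\alpha$, and $\bar z=\max_\alpha|z_\alpha|$. The dilute limit is $\lambda\to0$ with all other parameters fixed.

\subsubsection{Debye units}
Put $\kappa=(4\pi\ell\lambda)^{1/2}$ and $\ve=4\pi\kappa\ell$. We measure lengths in units of $\kappa^{-1}$, and rescale time so that diffusion constants are unchanged. The activities become $c_\alpha/\ve$, the radii $\ve r_\alpha$, and the Coulomb potential $\ve G$. Here and below
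\[
G(x)=\frac1{4\pi|x|},\qquad Y(x)=\frac{e^{-|x|}}{4\pi|x|}.
\]

The ions live on the torus $\T=\R^3/L\mathbb Z^3$, $L\ge1$, where $|x|$ denotes the distance to $0$. We sum the periodic images of $G$ with the convergence factor $e^{-|x|/L}$, which disappears in the thermodynamic limit. This gives the Green function $G_L$ of $-\Delta+L^{-2}$ on $\T$. Since $G_L(x)=L^{-1}G_1(x/L)$, we have $|G_L-G|\le C/L$.

Following \cite{On39}, we spread each charge inside its core. Let $\theta(x)=\ve^{-3}\theta_1(x/\ve)$, where $\theta_1$ is a smooth radial probability density supported in $B(0,r_-)$. The pair potential is
\[
g=\ve\,\theta*G_L .
\]
By the mean value property, at all distances allowed by the cores $g$ equals $\ve G_L$ times a constant $1+O(\ve^2/L^2)$. Moreover
\begin{equation}\label{eq:g}
(-\Delta+L^{-2})g=\ve\theta,\qquad \frac{c\,\ve}{\ve+|x|}\le g(x)\le\frac{C\ve}{\ve+|x|}.
\end{equation}
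Unless stated otherwise, constants do not depend on $\ve$ or $L$.

\subsubsection{Equilibrium state}
A configuration $\omega$ of the untagged ions is a finite set of points $x_j\in\T$ with species $\alpha_j$. We write $z_j=z_{\alpha_j}$, and similarly for the other parameters. The Gibbs measure $\PP$ has density proportional to
\[
\one_{\{\text{no two ions overlap}\}}\exp\Big(-\sum_{i<j}z_iz_j\,g(x_i-x_j)\Big)
\]
with respect to the Poisson process with intensities $c_\alpha/\ve$. It is translation invariant, and the number of ions is bounded. Define
\[
\phi(x)=\sum_jz_j\,g(x-x_j),\qquad w_\alpha(x)=e^{-z_\alpha\phi(x)}\,\one_\alpha(x),
\]
where $\one_\alpha(x)$ is the indicator that the ball $B(x,\ve r_\alpha)$ overlaps no ion. We use the same notation for the index $0$. We write $\phi_j$ for the value of $\phi(x_j)$ in the configuration $\omega\setminus j$.

The definition of $\PP$ gives the Georgii--Nguyen--Zessin formula \cite{NZ}: for $K$ bounded or nonnegative,
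\begin{equation}\label{eq:gnz}
\E\Big[\ve\sum_jK_{\alpha_j}(x_j,\omega\setminus j)\Big]=\sum_\alpha c_\alpha\int_\T\E\big[w_\alpha(y)K_\alpha(y,\omega)\big]\,dy .
\end{equation}
In particular the densities are $n_\alpha=\ve^{-1}c_\alpha\E w_\alpha$. The position $x$ of the tagged ion and the configuration $\omega$ have the joint law
\[
\frac{w_0(x)\,dx\,\PP(d\omega)}{L^3\,\E w_0}.
\]
Expectation under this law is denoted by $\langle\,\cdot\,\rangle$.

\subsection{Mobility and self-diffusion}

Given forces $\xi=(\xi_0,(\xi_j))$ on all the ions, let $\M(\xi)$ be the quadratic form of the mobility matrix. We consider two cases.

\smallskip
\noindent\textbf{(F)} \emph{No hydrodynamic interactions.} Here $\M(\xi)=\sum_iD_i|\xi_i|^2$, where the sum includes $i=0$. This corresponds to \eqref{eq:sde}.

\smallskip
\noindent\textbf{(H)} \emph{Rotne--Prager--Yamakawa interactions} \cite{RP,Yam}. In Debye units the solvent has viscosity $\eta/\ve$ with $\eta$ fixed. Ion $i$ has a hydrodynamic radius $\ve\varrho_i$ which depends only on its species, with $0<\varrho_i<r_i$ and $D_i=(6\pi\eta\varrho_i)^{-1}$. Let $\sigma_i(v)$ be the mean of a vector field $v$ over the sphere of radius $\ve\varrho_i$ around ion $i$. Then
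\begin{equation}\label{eq:rpy}
\M(\xi)=\sup_v\Big\{2\sum_i\xi_i\cdot\sigma_i(v)-\|v\|_*^2\Big\},\qquad \|v\|_*^2=\frac\eta\ve\int|\nabla v|^2 ,
\end{equation}
where $v$ runs over the divergence-free fields in $H^1(\T)$ of mean zero.

\smallskip
The dynamics is the reversible diffusion with Dirichlet form $\langle\M(\nabla F)\rangle$. Fix a unit vector $\be$. For the stationary process, the self-diffusion constant in the direction $\be$ is given by the standard formula \cite{DFGW,Spohn,Osada}
\begin{equation}\label{eq:var}
\DD=\DD(\ve,L)=\inf_F\big\langle\M(\xi^F)\big\rangle,\qquad \xi^F_0=\be+\nabla_xF,\quad \xi^F_j=\nabla_{x_j}F .
\end{equation}
The infimum is over functions $F(x,\omega)$ which are smooth and periodic in all positions. We take \eqref{eq:var} as the definition of $\DD$.

\section{Main result: the limiting law as $\ve\to0$}\label{sec:main}

\subsection{Preliminary on flows}

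Every $F$ in \eqref{eq:var} gives an upper bound on $\DD$. Lower bounds come from the dual objects.

\begin{Definition}
A \emph{flow of flux $\Theta$} is a family $J=(J_0,(J_j))$ of bounded $\R^3$-valued functions of $(x,\omega)$ which vanishes where $\one_0(x)=0$ and satisfies
\begin{equation}\label{eq:flow}
L^{-3}\int_\T\E\Big[J_0\cdot\xi^F_0+\sum_jJ_j\cdot\xi^F_j\Big]dx=\Theta\qquad\text{for all }F .
\end{equation}
\end{Definition}

Let $\M^*(J)=\sup_\xi\{2J\cdot\xi-\M(\xi)\}$. In case (F) this equals $\sum_i|J_i|^2/D_i$. The Cauchy--Schwarz inequality applied to \eqref{eq:flow} gives
\begin{equation}\label{eq:thomson}
\Theta^2\le\DD\;\E[w_0]\;\sup_x\E\big[e^{z_0\phi(x)}\M^*(J)\big].
\end{equation}

\subsection{Statement of the result}

From now on all limits, and the symbol $o(\cdot)$, refer to $\ve\to0$ and $L\to\infty$ \emph{with no relation between the two}.

\begin{Theorem}\label{thm:main}
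Assume \eqref{eq:neutral} and let $d=\sum_\alpha c_\alpha z_\alpha^2D_\alpha/(D_0+D_\alpha)$. Then $\ve n_\alpha\to c_\alpha$, and in both cases \textup{(F)} and \textup{(H)}
\begin{equation}\label{eq:main}
\lim\ \frac1\ve\Big(1-\frac{\DD(\ve,L)}{D_0}\Big)=\frac{z_0^2}{12\pi}\big(1-\sqrt d\big).
\end{equation}
\end{Theorem}

The proof occupies Section \ref{sec:proof}. Since $\ve n_\alpha\to c_\alpha$, it does not matter whether $\kappa$ and $d$ are computed from the activities or from the densities. As $\ve=4\pi\kappa\ell$, formula \eqref{eq:main} is Onsager's law \eqref{eq:law}. It holds in particular for both $\liminf_{L\to\infty}\DD(\ve,L)$ and $\limsup_{L\to\infty}\DD(\ve,L)$.

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

Compactly supported functions on $\R^3$ are regarded as functions on $\T$, with $L$ large enough. Constants may depend on the test functions in use, which stay fixed in the limit. We write $(f,h)=\int_{\R^3}f\cdot h$ and $\int_k=(2\pi)^{-3}\int_{\R^3}dk$. For a family $h=(h_\alpha)$ we set
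\[
\|h\|^2=\sum_\alpha c_\alpha(h_\alpha,h_\alpha),\qquad \bar h=\sum_\alpha c_\alpha z_\alpha h_\alpha .
\]
In Fourier space, $\be_\parallel=(k\cdot\be)k/k^2$ and $\be_\perp=\be-\be_\parallel$. The angular means of $|\be_\parallel|^2$ and $|\be_\perp|^2$ are $1/3$ and $2/3$. We shall use
\begin{equation}\label{eq:int}
\int_k\frac1{(k^2+p^2)(k^2+q^2)}=\frac1{4\pi(p+q)}\qquad(p\ge0,\ q>0).
\end{equation}

\subsection{A priori bounds}

\begin{proposition}\label{prop:max}
For every $Q>0$ there are $K$ and $\ve_Q>0$ with the following property. If $\ve\le\ve_Q$ and $L\ge1$, then for all $k$, all $y_1,\dots,y_k\in\T$ and all $q_1,\dots,q_k\in[0,Q]$,
\begin{equation}\label{eq:W}
\E\exp\Big(-\sum_iq_i\phi(y_i)-\sum_{i<j}q_iq_j\,g(y_i-y_j)\Big)\le e^{Kk}.
\end{equation}
The same holds if all the $q_i$ belong to $[-Q,0]$.
\end{proposition}

This is proved in Appendix \ref{app:max}. To keep track of orders of magnitude we introduce some terminology. The notation $O(\ve^{a-})$ means $O(\ve^{a'})$ for every $a'<a$.

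\begin{Definition}
Let $Z$ be a random variable depending on $\ve$, $L$ and possibly on points of $\T$. All bounds are understood to be uniform in $L$ and in these points. We call $Z$
\begin{itemize}
\item \emph{tame} if for each $p<\infty$ the moment $\E|Z|^p$ is bounded for $\ve$ small enough;
\item \emph{small} if it is tame and $\E|Z|^4=O(\ve^{2-})$;
\item \emph{negligible} if it is tame and $\E|Z|^2=O(\ve^{2-})$.
\end{itemize}
\end{Definition}

If $Z$ and $Z'$ are tame and $\E|Z|=O(\ve^{a-})$, then $\E|ZZ'|=O(\ve^{a-})$ by H\"older's inequality. Hence each class is stable under sums, under multiplication by tame variables, and under integration against kernels bounded in $L^1$. A negligible variable is small, and the product of two small variables is negligible. The product of a small and a negligible variable has expectation $o(\ve)$.

By Proposition \ref{prop:max} with $k=1$, the variable $e^{|\phi(x)|}$ is tame. By \eqref{eq:gnz}, the $k$-point correlation function of $\PP$ at non-overlapping points is
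\begin{equation}\label{eq:rho}
\rho_k=\ve^{-k}\,\E\Big[\prod_ic_{\alpha_i}w_{\alpha_i}(y_i)\Big]\exp\Big(-\sum_{i<j}z_{\alpha_i}z_{\alpha_j}g(y_i-y_j)\Big).
\end{equation}
Therefore $\rho_k\le C_k\ve^{-k}$ for each fixed $k$ and small $\ve$. It follows that $\PP(\one_\alpha(x)=0)\le C\ve^2$, so $1-\one_\alpha(x)$ is negligible. It also follows that $\ve N_\Lambda$ is tame, where $N_\Lambda$ is the number of ions in a ball $\Lambda$ of fixed radius. More generally,
\begin{equation}\label{eq:sums}
K_\alpha(y,\omega)\text{ tame}\quad\Longrightarrow\quad\ve\sum_{x_j\in\Lambda}K_{\alpha_j}(x_j,\omega\setminus j)\text{ tame}.
\end{equation}
Indeed, by H\"older's inequality the $p$-th moment of this sum is at most
\[
\big(\E(\ve N_\Lambda)^{2p-1}\big)^{1/2}\Big(\E\,\ve\sum_{x_j\in\Lambda}|K_{\alpha_j}(x_j,\omega\setminus j)|^{2p}\Big)^{1/2},
\]
and the last factor is bounded by \eqref{eq:gnz}.

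\subsection{Asymptotic expansion of the equilibrium state}

For $h_\alpha\in C_c^\infty(\R^3)$ with $\int h_\alpha=0$, put
\[
S_h=\ve\sum_jh_{\alpha_j}(x_j),\qquad \widetilde S_h=\ve\sum_jh_{\alpha_j}(x_j)\,e^{z_j\phi_j}.
\]
Both have mean zero, by \eqref{eq:gnz} and translation invariance.

\begin{proposition}\label{prop:static}
The variables $\phi(x)$, $S_h$ and $\widetilde S_h$ are small, $w_\alpha-1+z_\alpha\phi$ is negligible (also for the index $0$), and $\E\phi=O(\ve^{1-})$. Moreover, with $\phi=\phi(0)$,
\begin{align}
\ve^{-1}\E[\phi^2]&\to\frac1{4\pi},\label{eq:c1}\\
\ve^{-1}\E[\phi S_h]&\to(Y,\bar h), &\ve^{-1}\E[S_h^2]&\to\|h\|^2-(\bar h,Y*\bar h),\label{eq:c2}\\
\ve^{-1}\E[\phi\widetilde S_h]&\to(G,\bar h), &\ve^{-1}\E[\widetilde S_h^2]&\to\|h\|^2+(\bar h,G*\bar h).\label{eq:c3}
\end{align}
In particular $\ve n_\alpha=c_\alpha\E w_\alpha\to c_\alpha$.
\end{proposition}

\begin{proof}
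For bounded $u=(u_\alpha(y,\omega))$ define the compensated sum
\[
I(u)=\ve\sum_ju_{\alpha_j}(x_j,\omega\setminus j)-\sum_\alpha c_\alpha\int w_\alpha u_\alpha .
\]
Let $\partial^+_{y,\alpha}Z$ be the increment of $Z$ when an ion of species $\alpha$ is added at $y$. By \eqref{eq:gnz},
\begin{equation}\label{eq:ibp}
\E[I(u)Z]=\sum_\alpha c_\alpha\int\E\big[w_\alpha(y)\,u_\alpha(y)\,\partial^+_{y,\alpha}Z\big]dy .
\end{equation}
Adding this ion multiplies $w_{\alpha'}(y')$ by the Boltzmann factor $\Gamma$ of the pair. This factor is $e^{-z_\alpha z_{\alpha'}g(y-y')}$ if the two ions do not overlap, and $0$ if they do. In both cases $|1-\Gamma|\le Cg(y-y')$, by \eqref{eq:g}.

\smallskip
\emph{Step 1: deterministic integrands.} Suppose that $f$ does not depend on $\omega$ and that
\begin{equation}\label{eq:class}
|f_\alpha(y)|\le f^*(y):=\frac{Ce^{-|y|/2}}{\ve+|y|}.
\end{equation}
We claim that $X=I(f)$ is small. Since $f^**g\le C\ve$, we have
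$\|\partial^+_{y,\alpha}X\|_{L^q}\le C_q\,\ve(1+f^*(y))$ for every $q$. Take $Z=X^{p-1}$ in \eqref{eq:ibp}, with $p\ge4$ even. H\"older's inequality gives
\begin{align*}
\E X^p&\le C\int f^*\Big[\ve(1+f^*)\,\|X\|_{L^p}^{p-2}+\ve^{p-1}(1+f^*)^{p-1}\Big]\\
&\le C\ve\,\|X\|_{L^p}^{p-2}+C\ve^2,
\end{align*}
because $\int (f^*)^p\le C\ve^{3-p}$. Hence $\E X^p\le C_p\ve^2$, which proves the claim.

\smallskip
\emph{Step 2: the potential is small.} Let $Y_L$ be the Green function of $-\Delta+1+L^{-2}$ on $\T$. It is a sum of Yukawa potentials over periodic images. Thus $Y_L$ and $\nabla Y_L$ are bounded in $L^1$, the function $\theta*Y_L$ satisfies \eqref{eq:class}, and $\theta*Y_L\to Y$ pointwise outside $0$. Define
\[
X(x)=I(f^x),\qquad f^x_\alpha(y)=z_\alpha\,(\theta*Y_L)(x-y),\qquad \mc N=-\sum_\alpha c_\alpha z_\alpha w_\alpha .
\]
By Step 1, $X(x)$ is small. By \eqref{eq:g},
\[
(-\Delta+1+L^{-2})X=(-\Delta+L^{-2})\phi+\theta*\mc N .
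\]
The difference $\psi=\phi-X$ therefore satisfies
\begin{equation}\label{eq:pb}
(-\Delta+L^{-2})\psi=X-\theta*\mc N,\qquad \psi=Y_L*(\phi-\theta*\mc N).
\end{equation}
The second formula shows that $\psi$ and $\nabla\psi$ are tame. Consequently $\phi(x)-\phi(y)$ is small for $|x-y|\le\ve r_-$.

By neutrality,
\[
-\sum_\alpha c_\alpha z_\alpha e^{-z_\alpha\phi}=\mu\phi,\qquad \mu:=\sum_\alpha c_\alpha z_\alpha^2\int_0^1e^{-tz_\alpha\phi}\,dt .
\]
The field $\mu$ is tame. It is bounded below by a constant $\mu_0>0$, since valences of both signs occur. The difference $\mc N-\mu\phi$ is negligible, and $(\mu\phi)(x)-(\mu\phi)(y)$ is a tame multiple of $\phi(x)-\phi(y)$. So $\theta*\mc N-\mu\phi$ is small. The first formula in \eqref{eq:pb} now reads
\[
(-\Delta+L^{-2}+\mu)\psi=Z,\qquad Z:=(1-\mu)X-(\theta*\mc N-\mu\phi),
\]
and $Z$ is small. Multiply by $\psi^3$, integrate over $\T$ and take expectations. By translation invariance we get $\mu_0\|\psi(0)\|_{L^4}\le\|Z(0)\|_{L^4}$. Hence $\psi$ and $\phi$ are small.

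Taylor's formula now shows that $w_\alpha-1+z_\alpha\phi$ is negligible, and then $\phi-\mc N$ is negligible by \eqref{eq:neutral}. Write
\[
\psi=(Y_L-\theta*Y_L)*\phi+\theta*Y_L*(\phi-\mc N).
\]
Since $\|Y_L-\theta*Y_L\|_{L^1}\le C\ve$, we conclude that
\begin{equation}\label{eq:lin1}
\phi(x)-I(f^x)\quad\text{is negligible}.
\end{equation}
As $\E I(f^x)=0$, this gives $\E\phi=O(\ve^{1-})$.

\smallskip
\emph{Step 3: the two sums.} We have $S_h=I(h)+\sum_\alpha c_\alpha\int h_\alpha w_\alpha$ and $\int h_\alpha=0$. Hence
\begin{equation}\label{eq:lin2}
S_h-I(h)+\int\bar h\,\phi\quad\text{is negligible}.
\end{equation}
Next let $u_\alpha=h_\alpha(e^{z_\alpha\phi}-1)$. Then
\[
\widetilde S_h-I(h)=I(u)-\sum_\alpha c_\alpha\int h_\alpha(1-\one_\alpha).
\]
The last term is negligible, and $I(u)$ is tame by \eqref{eq:sums}. Expanding the square and applying \eqref{eq:gnz} once or twice to each term, we obtain
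\begin{multline*}
\E I(u)^2=\ve\sum_\alpha c_\alpha\int\E[wu^2]\,dy\\
+\sum_{\alpha,\alpha'}c_\alpha c_{\alpha'}\iint\E\Big[ww'\Big((1-\Gamma)\,uu'+\Gamma\,(\partial^+_{y',\alpha'}u)(\partial^+_{y,\alpha}u')\Big)\Big]dy\,dy'.
\end{multline*}
Here $w,u$ are evaluated at $(y,\alpha)$ and $w',u'$ at $(y',\alpha')$. The field $u$ is small and has bounded support. Both $1-\Gamma$ and the two increments are bounded by tame multiples of $\ve/|y-y'|$. Since $|y|^{-2}$ is locally integrable, $\E I(u)^2=O(\ve^{2-})$. Thus
\begin{equation}\label{eq:lin3}
\widetilde S_h-I(h)\quad\text{is negligible}.
\end{equation}
In particular $S_h$ and $\widetilde S_h$ are small.

\smallskip
\emph{Step 4: covariances.} For deterministic $f$, formula \eqref{eq:ibp} gives exactly
\[
\E[I(f)\phi(y)]=\sum_\alpha c_\alpha z_\alpha\,\E[w_\alpha]\,(g*f_\alpha)(y),\qquad
\E[I(f)S_h]=\ve\sum_\alpha c_\alpha\,\E[w_\alpha]\int f_\alpha h_\alpha .
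\]
We have $\E w_\alpha\to1$ and $g/\ve\to G$, and dominated convergence applies by \eqref{eq:g} and \eqref{eq:class}. Taking $f=f^x$ and using \eqref{eq:lin1}, we find
\[
\ve^{-1}\E[\phi^2]\to(Y,G)=\frac1{4\pi},\qquad\ve^{-1}\E[\phi(x)S_h]\to Y*\bar h(x).
\]
Taking $f=h$, we find
\[
\ve^{-1}\E[I(h)\phi(x)]\to G*\bar h(x),\qquad\ve^{-1}\E[I(h)S_h]\to\|h\|^2 .
\]
These quantities are bounded uniformly in $x$. Multiplying \eqref{eq:lin2} by $S_h$ and taking expectations completes \eqref{eq:c2}. Multiplying it by $I(h)$ and using \eqref{eq:lin3} completes \eqref{eq:c3}.
\end{proof}

\subsection{Upper bound: the corrector}

In this subsection and the next we work in case (F).

\begin{proposition}\label{prop:upper}
We have $\limsup\ve^{-1}(\DD/D_0-1)\le-z_0^2(1-\sqrt d)/(12\pi)$.
\end{proposition}

\begin{proof}
Take $F=\ve\sum_jf_{\alpha_j}(x_j-x)$ with $f_\alpha\in C_c^\infty(\R^3)$. By translation invariance we may set $x=0$. Then $\xi^F_0=\be-S$, where $S=S_{\nabla f}$ is defined componentwise, and $\xi_j^F=\ve\nabla f_{\alpha_j}(x_j)$. Since $\E S=0$, Proposition \ref{prop:static} gives
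\[
\E[w_0S]=-z_0\E[\phi S]+o(\ve),\qquad \E[w_0|S|^2]=\E|S|^2+o(\ve).
\]
The sum $\ve\sum_jD_j|\nabla f_{\alpha_j}(x_j)|^2$ is tame, and $w_0\to1$ in $L^2$. By \eqref{eq:var} and \eqref{eq:c2},
\[
\limsup\frac1\ve\Big(\frac\DD{D_0}-1\Big)\le2z_0(Y,\be\cdot\nabla\bar f)-(\nabla\bar f,Y*\nabla\bar f)+\sum_\alpha c_\alpha\frac{D_0+D_\alpha}{D_0}\int|\nabla f_\alpha|^2 .
\]
Choose $f_\alpha=z_\alpha D_0\,u/(D_0+D_\alpha)$, so that $\bar f=(1-d)u$. With $h=\nabla u$, the right side becomes
\[
(1-d)\int_k\frac{2z_0\,\be\cdot\hat h+(k^2+d)|\hat h|^2}{1+k^2}.
\]
This expression is continuous in $h\in L^2$. The field with $\hat h=-z_0\be_\parallel/(k^2+d)$ is curl free and in $L^2$, so it is an $L^2$ limit of gradients of test functions. At this field, by \eqref{eq:int}, the expression equals
\[
-\frac{z_0^2(1-d)}3\int_k\frac1{(1+k^2)(k^2+d)}=-\frac{z_0^2(1-\sqrt d)}{12\pi}.\qedhere
\]
\end{proof}

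\subsection{Lower bound: the flow}\label{sec:lower}

\begin{proposition}\label{prop:lower}
We have $\limsup\ve^{-1}(D_0/\DD-1)\le z_0^2(1-\sqrt d)/(12\pi)$.
\end{proposition}

We first deform vector fields so that they avoid the cores. We then build a flow, compute its energy and optimize.

\subsubsection{Avoiding the cores}
Let $\delta=2\ve r_+$, so that overlapping ions are at distance less than $\delta$. A \emph{cluster} of $\omega$ is a connected component of $\bigcup_jB(x_j,2\delta)$. A cluster with $k$ ions has diameter at most $4\delta k$. Call $\omega$ \emph{good} if each cluster has fewer than $L/(16\delta)$ ions. Let $m(x,\omega)$ be the number of ions in the cluster containing $x$ (zero if there is none), plus one if $\omega$ is not good. Appendix \ref{app:cluster} shows that for all $p\ge1$
\begin{equation}\label{eq:m}
\E\,m(x,\omega)^p\le C_p\,\ve^2 .
\end{equation}

Let $\chi_0\in C_c^\infty(B(0,2);[0,1])$ equal $1$ on $B(0,1)$, and put
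\[
\chi(x)=1-\prod_j\Big(1-\chi_0\Big(\frac{x-x_j}\delta\Big)\Big).
\]
The cores bound the number of ions in a ball of radius $2\delta$, so $|\nabla\chi|\le C/\delta$. For good $\omega$, choose measurably a point $x_{\mc C}$ in each cluster $\mc C$. For a smooth vector field $v$ on $\T$, let $P_\omega v=v$ outside the clusters, and
\[
P_\omega v(x)=(1-\chi(x))\,v(x)-\tfrac12\nabla\chi(x)\times\big(v(x_{\mc C})\times(x-x_{\mc C})\big),\qquad x\in\mc C .
\]
If $\omega$ is not good, let $P_\omega=0$.

The field $P_\omega v$ is smooth and vanishes on $\bigcup_jB(x_j,\delta)$. It equals $v$ near any point where $m=0$. Suppose that $\omega$ is good. For constant $v$ we have $P_\omega v=v-\frac12\curl\big(\chi\,v\times(x-x_{\mc C})\big)$ on $\mc C$, so $P_\omega v$ is divergence free and has mean $v$. For general $v$, subtracting the constant $v(x_{\mc C})$ gives
\[
\dv P_\omega v=(1-\chi)\dv v-\nabla\chi\cdot(v-v(x_{\mc C}))\qquad\text{on }\mc C .
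\]
Hence, for all $\omega$,
\begin{equation}\label{eq:P}
|P_\omega v(x)|+|\dv P_\omega v(x)|\le C\,(1+m(x,\omega))\,\|v\|_{C^1}.
\end{equation}

\subsubsection{Construction of the flow}
Let $A_\alpha\in C_c^\infty(\R^3\setminus\{0\};\R^{3\times3})$, and define vector fields $a_\alpha,b_\alpha$ by
\begin{equation}\label{eq:ab}
a_{\alpha,l}=\sum_i\partial_iA_{\alpha,il},\qquad b_{\alpha,i}=\sum_l\partial_lA_{\alpha,il}.
\end{equation}
We regard $A_\alpha(y-x)$ as a vector field in $x$ through its first index, and in $y$ through its second index. The divergences $\dv_x$ and $\dv_y$ are understood accordingly. Fix $\zeta\in C_c^\infty(\R^3\setminus\{0\})$ equal to $1$ on the supports of the $A_\alpha$, and apply $P_\omega$ in both variables:
\[
A^\omega_\alpha(x,y)=\zeta(y-x)\,(P_\omega\otimes P_\omega)\big[A_\alpha(y-x)\big].
\]
For small $\ve$, this vanishes when $|x-y|<\delta$, and when $x$ or $y$ is at distance less than $\delta$ from an ion of $\omega$. Define
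\begin{equation}\label{eq:J}
\begin{split}
J_0&=P_\omega\be(x)+\ve\sum_je^{z_j\phi_j}\,\dv_yA^{\omega\setminus j}_{\alpha_j}(x,x_j),\\
J_j&=-\ve\,e^{z_j\phi_j}\,\dv_xA^{\omega\setminus j}_{\alpha_j}(x,x_j).
\end{split}
\end{equation}

\begin{lemma}\label{lem:flow}
The family $J$ is a flow of flux $\PP(\omega\text{ is good})=1-O(\ve^2)$. The variables
\begin{equation}\label{eq:err}
J_0-\be\qquad\text{and}\qquad\ve\sum_j\big|\ve^{-1}J_j-a_{\alpha_j}(x_j-x)\big|^2
\end{equation}
are tame and tend to $0$ in every $L^p$. Moreover
\begin{equation}\label{eq:J0}
\E[w_0]\;\E\big[e^{z_0\phi(x)}|J_0|^2\big]=1+\ve\,\mc B(b)+o(\ve),
\end{equation}
where
\[
\mc B(b)=\frac{z_0^2}{4\pi}+2z_0(G,\be\cdot\bar b)+\|b\|^2+(\bar b,G*\bar b).
\]
All these estimates are uniform in $x$.
\end{lemma}

\begin{proof}
By construction $J=0$ when the tagged ion overlaps another ion. The term $P_\omega\be$ contributes $\PP(\omega\text{ is good})$ to the left side of \eqref{eq:flow}, since for good $\omega$ it is divergence free in $x$ with mean $\be$.

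To the other terms we apply \eqref{eq:gnz}. The weight $e^{z_\alpha\phi(y)}$ cancels the exponential in $w_\alpha(y)$. The indicator $\one_\alpha(y)$ can be dropped, because $A^\omega_\alpha$ and its derivatives vanish where it is zero. With $H(x,y)=F(x,\omega\cup\{(y,\alpha)\})$, these terms contribute
\[
L^{-3}\sum_\alpha c_\alpha\,\E\iint\Big[\dv_yA^\omega_\alpha\cdot(\be+\nabla_xH)-\dv_xA^\omega_\alpha\cdot\nabla_yH\Big]dx\,dy .
\]
This is zero, by integration by parts and the symmetry of mixed derivatives. The bound on the flux follows from \eqref{eq:m}.

Let $\tilde m(x,y,\omega)=(1+m(x,\omega))(1+m(y,\omega))-1$. It is a nonnegative integer, and by \eqref{eq:m} all its moments are $O(\ve^2)$. Where $\tilde m=0$, the field $A^\omega_\alpha$ coincides locally with $A_\alpha(y-x)$. Elsewhere we use \eqref{eq:P} in each variable. This gives
\[
\big|\dv_yA^\omega_\alpha-b_\alpha(y-x)\big|+\big|\dv_xA^\omega_\alpha+a_\alpha(y-x)\big|\le C\,\tilde m\;\one_{\operatorname{supp}\zeta}(y-x).
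\]
Let $\widetilde S$ be the variable $\widetilde S_b$ translated to $x$. By \eqref{eq:gnz} and \eqref{eq:sums},
\[
J_0=\be+\widetilde S+\mc R,\qquad \mc R\text{ tame},\qquad\E|\mc R|=O(\ve^{2-}).
\]
In the same way, since $e^{z_\alpha\phi}-1$ is small, the second variable in \eqref{eq:err} is tame and tends to $0$ in $L^1$. This proves the assertions on \eqref{eq:err}.

In \eqref{eq:J0}, the term $\mc R$ contributes $O(\ve^{2-})$. Put $t=z_0\phi(x)$. Since $t$ and $\widetilde S$ are small and $\E\widetilde S=0$,
\begin{align*}
\E w_0&=1-\E t+\tfrac12\E t^2+o(\ve),\\
\E\big[e^t|\be+\widetilde S|^2\big]&=1+\E t+\tfrac12\E t^2+2\,\E[t\,\be\cdot\widetilde S]+\E|\widetilde S|^2+o(\ve).
\end{align*}
As $\E t=O(\ve^{1-})$, the product is $1+\E|t\be+\widetilde S|^2+o(\ve)$. We conclude by \eqref{eq:c1} and \eqref{eq:c3}.
\end{proof}

\subsubsection{Optimization}
Let $\mc K$ be the space of pairs $(a,b)$ of families of vector fields such that $\dv a_\alpha=\dv b_\alpha$ for all $\alpha$ and
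\[
\sum_\alpha\int_k\Big(|\hat a_\alpha|^2+(1+k^{-2})|\hat b_\alpha|^2\Big)<\infty .
\]
We take this sum as the squared norm. The functional $\mc B$, written in Fourier variables, is continuous on $\mc K$. For its linear term this follows from $\int_kk^{-2}(1+k^2)^{-1}<\infty$.

\begin{lemma}\label{lem:dense}
The pairs \eqref{eq:ab} are dense in $\mc K$.
\end{lemma}

\begin{proof}
Pairs whose Fourier transforms have compact support in $\R^3\setminus\{0\}$ are dense. Such a pair satisfies \eqref{eq:ab} with the matrix field $A\in H^1(\R^3)$ given, for each species, by
\[
\sqrt{-1}\,\hat A_{il}=\frac{\hat b_ik_l+k_i\hat a_l}{k^2}-\frac{k_ik_l\,(k\cdot\hat a)}{k^4}.
\]
The map $A\mapsto(a,b)$ is continuous from $H^1$ to $\mc K$, and $C_c^\infty(\R^3\setminus\{0\})$ is dense in $H^1(\R^3)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:lower}]
By Lemma \ref{lem:flow}, and since $e^{z_0\phi}\to1$ in every $L^p$,
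\[
\ve^{-1}\E\Big[e^{z_0\phi(x)}\sum_j\frac{|J_j|^2}{D_j}\Big]\to\mc E(a):=\sum_\alpha\frac{c_\alpha}{D_\alpha}\int|a_\alpha|^2 .
\]
Together with \eqref{eq:thomson} and \eqref{eq:J0}, this gives
\[
\limsup\ve^{-1}(D_0/\DD-1)\le\mc B(b)+D_0\,\mc E(a).
\]
By Lemma \ref{lem:dense} this bound holds for every $(a,b)\in\mc K$. We choose
\[
\hat a^\circ_\alpha=-z_0z_\alpha\frac{D_\alpha}{D_0+D_\alpha}\,\frac{\be_\parallel}{k^2+d},\qquad
\hat b^\circ_\alpha=\hat a^\circ_\alpha-z_0z_\alpha\frac{\be_\perp}{k^2+1}.
\]
Then $\bar b^\circ$ has Fourier transform $-z_0\big(d\,\be_\parallel/(k^2+d)+\be_\perp/(k^2+1)\big)$, and
\[
\|b^\circ\|^2+D_0\,\mc E(a^\circ)=z_0^2\int_k\Big(\frac{d\,|\be_\parallel|^2}{(k^2+d)^2}+\frac{|\be_\perp|^2}{(k^2+1)^2}\Big).
\]
Adding the remaining terms of $\mc B$ and using \eqref{eq:int}, we get
\begin{equation}\label{eq:opt}
\begin{split}
\mc B(b^\circ)+D_0\,\mc E(a^\circ)&=\frac{z_0^2}{4\pi}-z_0^2\int_k\Big(\frac{d\,|\be_\parallel|^2}{k^2(k^2+d)}+\frac{|\be_\perp|^2}{k^2(k^2+1)}\Big)\\
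&=\frac{z_0^2}{4\pi}\Big(1-\frac{\sqrt d}3-\frac23\Big)=\frac{z_0^2(1-\sqrt d)}{12\pi}.
\end{split}
\end{equation}
This proves the proposition.
\end{proof}

Propositions \ref{prop:upper} and \ref{prop:lower} prove Theorem \ref{thm:main} in case (F).

\subsection{Hydrodynamic interactions}

We now prove the same two propositions in case (H). In both, the reason why the constant does not change is that the solvent is incompressible.

\subsubsection{Upper bound}
Let $T(y)=(\mathrm{Id}+y\otimes y/|y|^2)/(8\pi|y|)$ be the Oseen tensor and $T_L$ its periodic counterpart of mean zero. By scaling, $|T_L-T|\le C/L$ on the fundamental cube. Solving \eqref{eq:rpy} gives
\[
\M(\xi)=\frac\ve\eta\sum_{i,j}\xi_i\cdot T_{ij}\xi_j,
\]
where $T_{ij}$ is the mean of $T_L(y-y')$ over the hydrodynamic spheres of ions $i$ and $j$. By Stokes' law, $(\ve/\eta)T_{ii}=D_i\,\mathrm{Id}+O(\ve/L)$. For non-overlapping ions, $|T_{ij}|\le C/|x_i-x_j|$ and $T_{ij}\to T(x_i-x_j)$ pointwise. We set $T_{0j}=0$ if ions $0$ and $j$ overlap, since $w_0=0$ there.

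With the corrector of Proposition \ref{prop:upper} and $x=0$, we have
\[
\M(\xi^F)=(1+O(\ve/L))\sum_iD_i|\xi^F_i|^2+\frac\ve\eta\big(2\xi^F_0\cdot U+U'\big),
\]
where
\[
U=\ve\sum_jT_{0j}\nabla f_{\alpha_j}(x_j),\qquad U'=\ve^2\sum_{j\ne l}\nabla f_{\alpha_j}(x_j)\cdot T_{jl}\nabla f_{\alpha_l}(x_l).
\]
Both $U$ and $U'$ are bounded in $L^2$, because $\rho_k\le C_k\ve^{-k}$ and $|y|^{-2}$ is locally integrable. Also $w_0\to1$ and $w_0\xi^F_0\to\be$ in $L^2$. It therefore suffices to show that $\E U\to0$ and $\E U'\to0$.

By \eqref{eq:rho} and Proposition \ref{prop:static}, $\ve^2\rho_2\to c_\alpha c_{\alpha'}$ off the diagonal. With $f^c=\sum_\alpha c_\alpha f_\alpha$, dominated convergence gives
\[
\E U\to(T*\nabla f^c)(0),\qquad \E U'\to(\nabla f^c,T*\nabla f^c).
\]
Since $T$ is divergence free, $T*\nabla f^c=0$. So Proposition \ref{prop:upper} holds in case (H).

\subsubsection{Lower bound}
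We use the flow \eqref{eq:J}. By \eqref{eq:rpy}, $\M^*(J)\le\|v\|_*^2$ for every admissible $v$ with $\sigma_i(v)=J_i$ for all $i$. We construct such a $v$ when $\one_0(x)=1$. It will be supported in a ball of fixed radius around $x$, so we may compute in $\R^3$. A compactly supported divergence-free field has mean zero.

For $p\in\R^3$, let $V_i[p]=\curl\Psi$ be the Stokes flow in $\R^3$ of the hydrodynamic sphere of ion $i$ moving with velocity $p$. In coordinates centred at the ion,
\[
\Psi(y)=\Big(\frac{3\ve\varrho_i}{4|y|}-\frac{\ve^3\varrho_i^3}{4|y|^3}\Big)\,p\times y\quad\text{for }|y|\ge\ve\varrho_i,
\qquad\Psi(y)=\tfrac12\,p\times y\quad\text{otherwise}.
\]
Then $\sigma_i(V_i[p])=p$ and $\|V_i[p]\|_*^2=|p|^2/D_i$. This flow is driven by a uniform force on the sphere. It is thus orthogonal, for $\|\cdot\|_*$, to all divergence-free fields $v$ of finite energy with $\sigma_i(v)=0$.

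Fix $\chi_1\in C_c^\infty(B(0,1))$ equal to $1$ on a centred ball of radius larger than all the ratios $\varrho_i/r_i$. For $t\ge\ve r_i$, let $V_i^t[p]=\curl(\chi_1(y/t)\Psi)$. This field is supported in $\{|y|<t\}$, and
\begin{equation}\label{eq:stokes}
\sigma_i(V_i^t[p])=p,\qquad|V_i^t[p]|\le\frac{C\ve|p|}{\ve+|y|},\qquad\|V_i^t[p]-V_i[p]\|_*^2\le\frac{C\ve}t|p|^2 .
\end{equation}
By orthogonality, $\|V_i^t[p]\|_*^2\le(D_i^{-1}+C\ve/t)|p|^2$. For fixed $R\ge r_+$, the field $\ve^{-1}V_0^R[\be]$ converges, locally uniformly outside $0$, to
\[
\tau_R=\curl\Big(\chi_1(y/R)\,\frac{3\varrho_0}{4|y|}\,\be\times y\Big).
\]
This limit is divergence free and belongs to $L^2$.

Call ion $j$ \emph{isolated} if no other ion, the tagged one included, has its centre within distance $2R\ve$ of $x_j$. Let $t_j=R\ve$ if $j$ is isolated, and $t_j=\ve r_j$ otherwise. The balls $B(x_j,t_j)$ are disjoint and miss the core of the tagged ion. Therefore the field
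\[
v=V_0^R[J_0]+\sum_jV_j^{t_j}[p_j],\qquad p_j=J_j-\sigma_j(V_0^R[J_0]),
\]
satisfies $\sigma_i(v)=J_i$ for all $i$. By orthogonality and \eqref{eq:stokes},
\begin{equation}\label{eq:v}
\|v\|_*^2=\frac{|J_0|^2}{D_0}+\|v-V_0[J_0]\|_*^2\le\frac{|J_0|^2}{D_0}+\ve\Big(\frac{C|J_0|}{\sqrt R}+\sqrt Z\Big)^2,
\end{equation}
where
\[
Z=\ve\sum_j\Big(\frac1{D_j}+\frac{C\ve}{t_j}\Big)\Big|\frac{p_j}\ve\Big|^2 .
\]
Here $C$ depends neither on $R$ nor on the $A_\alpha$. We claim that, uniformly in $x$ and with a constant of the same kind,
\begin{equation}\label{eq:Z}
\limsup\E\big[e^{z_0\phi(x)}Z\big]\le(1+C/R)\,\mc E(a-\tau_R).
\end{equation}

To see this, put $y_j=x_j-x$ and write
\[
\frac{p_j}\ve=\Big[a_{\alpha_j}(y_j)-\ve^{-1}\sigma_j(V_0^R[\be])\Big]+\Big[\frac{J_j}\ve-a_{\alpha_j}(y_j)\Big]-\ve^{-1}\sigma_j(V_0^R[J_0-\be]).
\]
Let $\beta(y)=\one_{\{|y|\le R'\}}/(\ve+|y|)$, with $R'$ large and fixed. The first term is bounded by a multiple of $\beta(y_j)$ and converges pointwise to $(a_{\alpha_j}-\tau_R)(y_j)$. The third is bounded by a multiple of $|J_0-\be|\,\beta(y_j)$. The variable $Z_0=\ve\sum_j\beta(y_j)^2$ is bounded in $L^2$, since
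\[
\E Z_0^2\le C\Big(\int\beta^2\Big)^2+C\ve\int\beta^4 .
\]
By the bounds on $\rho_1$ and $\rho_2$, the part of $Z_0$ due to ions which are not isolated has expectation $O(\ve)$. It therefore tends to $0$ in $L^{3/2}$.

By H\"older's inequality and Lemma \ref{lem:flow}, we may thus discard the second and third terms, replace $t_j$ by $R\ve$, and replace $e^{z_0\phi}$ by $1$, at a total cost $o(1)$. What remains is the expectation of a sum of one-particle terms, and \eqref{eq:Z} follows by dominated convergence.

Insert \eqref{eq:v} in \eqref{eq:thomson}, and use \eqref{eq:J0}, \eqref{eq:Z} and Minkowski's inequality. This gives
\[
\limsup\frac1\ve\Big(\frac{D_0}\DD-1\Big)\le\mc B(b)+D_0\Big(\frac C{\sqrt R}+\sqrt{(1+C/R)\,\mc E(a-\tau_R)}\Big)^2 .
\]
By Lemma \ref{lem:dense} this holds on all of $\mc K$. Since $\dv\tau_R=0$, the pair $(a^\circ+\tau_R,b^\circ)$ belongs to $\mc K$. We take this pair, let $R\to\infty$ and use \eqref{eq:opt}. So Proposition \ref{prop:lower} holds in case (H), and the proof of Theorem \ref{thm:main} is complete. \qed

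\section{Open questions}\label{sec:open}

\subsection{Sharper statements}
The theorem gives no rate for the remainder. It does not show that $\DD(\ve,L)$ converges as $L\to\infty$ at fixed $\ve$, only that all limit points obey the same law. It concerns the grand canonical ensemble, and in case (H) it does not cover the exact mobility of rigid spheres, which degenerates at contact.

\subsection{Viscosity}
Falkenhagen and Dole \cite{FD} predicted a square root law for the excess viscosity of an electrolyte. The flow of Section \ref{sec:lower} relies on the mobility of the tagged ion itself. A macroscopic shear has no such mobility, and an upper bound on the viscosity seems to require information on the relaxation of the gas.

\appendix

\section{A maximum principle for test charges}\label{app:max}

We prove Proposition \ref{prop:max}. Changing the signs of all valences, it is enough to consider $q_i\ge0$. We may increase $Q$. The logarithm of the left side of \eqref{eq:W} is convex in each $q_i$ separately, so we may take $q_i\in\{0,Q\}$ and drop the zero charges. Let $W(y_1,\dots,y_k)$ be the left side of \eqref{eq:W} with all $q_i=Q$.

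For fixed $\ve$ and $L$, the field $\phi$ is bounded and $\min g>0$. Hence $e^{-Kk}W$ tends to $0$ as $k\to\infty$, uniformly in the points. It therefore attains its maximum over $k\ge0$ and $y_1,\dots,y_k$. Its value at $k=0$ is $1$. We suppose that a maximizer has $k\ge1$, and derive a contradiction when $K$ is large and $\ve$ is small.

\subsection{Consequences of maximality}
Put $x=y_k$. Let $\PP^*$ be the probability measure proportional to $e^{-Q\sum_{i\le k}\phi(y_i)}\,\PP$, and let
\[
\Phi=\phi+Q\sum_{i<k}g(\,\cdot-y_i).
\]
We can remove the charge at $x$, move it to a point $y$, or add a new charge at $y$. Maximality gives, respectively,
\begin{equation}\label{eq:three}
\E^*e^{Q\Phi(x)}\le e^{-K},\qquad\E^*e^{Q(\Phi(x)-\Phi(y))}\le1,\qquad\E^*e^{-Q\Phi(y)}\le e^{K+Q^2\|g\|_\infty}.
\end{equation}
By Jensen's inequality, the smooth function $\E^*\Phi$ has a negative minimum at $x$. Thus $(-\Delta+L^{-2})\E^*\Phi<0$ at $x$. Let $n^*_\alpha(y)$ be the density of species $\alpha$ under $\PP^*$. The test charges are positive, so \eqref{eq:g} yields
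\begin{equation}\label{eq:contra}
\int\theta(x-y)\sum_\alpha z_\alpha n^*_\alpha(y)\,dy<0 .
\end{equation}
By \eqref{eq:gnz},
\begin{equation}\label{eq:nstar}
\ve n_\alpha^*(y)=c_\alpha\,e^{-Qz_\alpha g(y-x)}\,\E^*\big[e^{-z_\alpha\Phi(y)}\one_\alpha(y)\big].
\end{equation}
We shall show that $\Phi$ is very negative near $x$. Positive ions then dominate there, which contradicts \eqref{eq:contra}.

\subsection{A Harnack inequality}
Let $\Lambda=B(x,16\ve r_+)$. Let $G_\Lambda$ and $\Pi(y,\cdot)$ be the Dirichlet Green function and the Poisson kernel of $-\Delta+L^{-2}$ in $\Lambda$. For $y\in\Lambda$,
\[
\Phi(y)=\int\Phi\,d\Pi(y,\cdot)+\sum_{i<k}U_i(y)+O(1),\qquad U_i(y)=\ve Q\int_\Lambda G_\Lambda(y,y')\,\theta(y'-y_i)\,dy' .
\]
The error is the Green potential of $\ve\sum_jz_j\theta(\cdot-x_j)$. Its bound is deterministic: the cores are disjoint, so this source is at most $C\ve^{-2}$, while $\int_\Lambda G_\Lambda\le C\ve^2$.

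There is a constant $t\ge2$, independent of $Q$ and $K$, such that
\[
\Pi(y,\cdot)\le t\,\Pi(x,\cdot),\qquad U_i(y)\le t\,U_i(x)\qquad\text{for }|y-x|\le3\ve r_+ .
\]
The first bound is Harnack's inequality. So is the second if the support of $\theta(\cdot-y_i)$ misses $B(x,8\ve r_+)$. Otherwise this support lies in $B(x,10\ve r_+)$, and by scaling $cQ\le U_i\le CQ$ on $B(x,3\ve r_+)$.

The measure $\nu=t\,\Pi(x,\cdot)-\Pi(y,\cdot)$ is nonnegative. Its mass is $\tau=t-1+O(\ve^2)$, because each Poisson kernel has mass $1+O(\ve^2)$. We obtain $t\Phi(x)-\Phi(y)\ge\int\Phi\,d\nu-C$, that is,
\[
\Phi(y)\le(t-\tau)\Phi(x)+\int\big(\Phi(x)-\Phi(y')\big)\,\nu(dy')+C .
\]
Assume that $Q\ge t\bar z$, and let $0\le s\le\bar z$. We apply Jensen's inequality to the probability measure $\nu/\tau$, and then H\"older's inequality with the first two bounds in \eqref{eq:three}. The H\"older weights $s(t-\tau)/Q$ and $s\tau/Q$ add up to at most $1$, and $t-\tau\ge1/2$. The result is
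\begin{equation}\label{eq:neg}
\E^*e^{s\Phi(y)}\le Ce^{-Ks/(2Q)}\qquad\text{for }|y-x|\le3\ve r_+ ,
\end{equation}
with $C$ independent of $K$.

\subsection{Conclusion}
Let $|y-x|\le3\ve r_+$. If $z_\alpha<0$, then \eqref{eq:nstar} and \eqref{eq:neg} give
\begin{equation}\label{eq:minus}
\ve n^*_\alpha(y)\le C_Q\,e^{-K|z_\alpha|/(2Q)}.
\end{equation}
If $z_\alpha>0$, the third bound in \eqref{eq:three} gives $\ve n_\alpha^*(y)\le C_{K,Q}$. For $|y-x|\le\ve r_-$ we deduce, using \eqref{eq:neg} once more, that
\[
\PP^*(\one_\alpha(y)=0)\le C_{K,Q}\,\ve^2,\qquad\PP^*(\Phi(y)>0)\le Ce^{-K\bar z/(2Q)}.
\]
If $K$ is large, and $\ve$ is small depending on $K$, both probabilities are at most $1/4$. Then \eqref{eq:nstar} gives
\[
\ve n_\alpha^*(y)\ge\tfrac12c_\alpha\,e^{-Q\bar z\|g\|_\infty}\qquad\text{for }z_\alpha>0 .
\]
This lower bound does not depend on $K$, and $\|g\|_\infty\le C$. By \eqref{eq:minus}, we can therefore fix $K$ so large that $\sum_\alpha z_\alpha n^*_\alpha>0$ on $B(x,\ve r_-)$ for all small $\ve$. This contradicts \eqref{eq:contra}. \qed

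\section{Size of the clusters}\label{app:cluster}

We prove \eqref{eq:m}. By \eqref{eq:rho} and Proposition \ref{prop:max} with $Q=\bar z$, the correlation functions of ions of the same sign satisfy $\rho_n\le(C/\ve)^n$. Here $C$ and the admissible range of $\ve$ do not depend on $n$.

Divide $\T$ into equal cubes of side between $\delta$ and $2\delta$. Suppose that the cluster containing $x$ has at least $k$ ions. We can select $k$ of them whose balls $B(x_j,2\delta)$ have a connected union containing $x$. The cubes which meet these balls form a connected set of at most $Ck$ cubes, containing $x$. There are at most $C^k$ such sets. Among the selected ions, at least $n=\lceil k/2\rceil$ have the same sign. The probability that a given set contains $n$ ions of the same sign is at most
\[
\frac{2\,(Ck\delta^3/\ve)^n}{n!}\le(C'\ve^2)^n .
\]
Hence the cluster containing $x$ has at least $k$ ions with probability at most $(C\ve)^{\max(k,2)}$.

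Every cluster contains the centre of one of the cubes. So the probability that $\omega$ is not good is at most $(L/\delta)^3(C\ve)^{L/(16\delta)}$, which is $O(\ve^2)$ uniformly in $L\ge1$. Summing over $k$ gives \eqref{eq:m}. \qed

\end{document}
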